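\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\bh}{\mathbf h}
\newcommand{\tg}{\tilde g}
\newcommand{\uc}{u^{\rm c}}
\newcommand{\one}{\mathbf 1}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title{The third order energy of dilute Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider bosons in three dimensions with a repulsive radial interaction of finite range and scattering length $a$, hard spheres included. We prove Wu's formula for the ground state energy density in the thermodynamic limit,
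\[
e(\rho)=4\pi a\rho^2\Big(1+\tfrac{128}{15\sqrt\pi}\sqrt{\rho a^3}+8\big(\tfrac{4\pi}3-\sqrt3\big)\rho a^3\log(\rho a^3)+O(\rho a^3)\Big).
\]
The main result is the lower bound. The upper bound was known for square integrable potentials, and we extend it to the whole class by a comparison inequality.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to establish the third term in the low density expansion of the ground state energy of a Bose gas. The first two terms were predicted by Lee, Huang and Yang \cite{LHY}, following the work of Bogolubov \cite{Bog}. Two years later Wu \cite{Wu}, Hugenholtz and Pines \cite{HP}, and Sawada \cite{Sa} found a logarithmic correction. It comes from three-particle processes, and yet it depends on the interaction only through the scattering length. The term after it is not expected to have this property \cite{Tan}.

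The leading term was proved as an upper bound by Dyson \cite{Dy} and as a lower bound by Lieb and Yngvason \cite{LY}. Yau and Yin \cite{YY} obtained the Lee-Huang-Yang term as an upper bound, see also \cite{BCS}. For hard spheres and other non-integrable potentials this was achieved only recently \cite{BBCOS1,BBCOS2}. The matching lower bound is due to Fournais and Solovej, who treated integrable potentials in \cite{FS1} and general ones in \cite{FS2}. Proofs that also cover low temperatures are in \cite{HHNST,FJGMOT}. All these lower bounds localize the gas to boxes somewhat larger than the healing length, and have a relative error $(\rho a^3)^{1/2+\eta}$ with a small $\eta>0$.

Wu's term was derived in the Gross-Pitaevskii regime by Caraci, Olgiati, Saint Aubin and Schlein \cite{COSS}. In the thermodynamic limit, Brooks, Oldenburg, Saint Aubin and Schlein \cite{BOSS} proved it as an upper bound for potentials in $L^2$. The lower bound is stated as an open problem in \cite{BOSS,BBCOS2}. Condensation and depletion in the thermodynamic limit are the subject of the recent preprints \cite{OA1,OA2}. We neither use nor prove condensation.

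We now state the result. The Hamiltonian of $N$ bosons is
\[
H_N=\sum_{i=1}^N-\Delta_i+\sum_{i<j}v(x_i-x_j),
\]
understood as a quadratic form.

\begin{assumption}[Potentials]\label{as:v}
The potential $v:\R^3\to[0,\infty]$ is measurable and radial, vanishes for $|x|>R$, and has scattering length $a>0$.
\end{assumption}

Let $e(\rho)$ be the limit of the ground state energy per volume in a cube of side $L\to\infty$ with $N/L^3\to\rho$. The limit exists and is the same for Dirichlet and periodic boundary conditions \cite{Ru,Ro}.

\begin{theorem}[Wu's formula]\label{thm:main}
There are constants $c,C>0$, depending only on an upper bound for $R/a$, such that under Assumption~\ref{as:v} and for $\rho a^3\le c$,
\begin{equation}\label{eq:main}
\Big|e(\rho)-4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+8\Big(\frac{4\pi}3-\sqrt3\Big)\rho a^3\log(\rho a^3)\Big)\Big|\le C\rho^3a^4 .
\end{equation}
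\end{theorem}

The proof of the lower bound is self-contained. For the upper bound we use \cite[Theorem~1]{BOSS}, which states that the upper bound in \eqref{eq:main} holds at small density, with a constant depending on $v$, if $v\ge0$ is radial, compactly supported and in $L^2$. We apply it to one square well shell, and pass to all other potentials by Theorem~\ref{thm:comp} below.

\section{The scattering solution and the Bogolubov kernel}

We refer to \cite[Appendix C]{LSSY} and \cite{FS2} for the following facts. The number $4\pi a$ is the minimum of $\int(|\nabla f|^2+\frac12vf^2)$ over $1-f\in\dot H^1(\R^3)$. The minimizer $f$ is radial and non-decreasing, $0\le f\le1$, and $f=1-a/|x|$ for $|x|\ge R$. From now on we choose units with $a=1$, so that $R\ge1$. If $v$ is bounded, then $f>0$ and $u_0=-\log f$ satisfies
\begin{equation}\label{eq:scat}
\Delta u_0-|\nabla u_0|^2+\tfrac12v=0 .
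\end{equation}

Let $\xi$ be the power of two with $\frac12\rho^{-1/2}<\xi\le\rho^{-1/2}$. This is the healing length. With $\mu=8\pi\rho$ we define $u_B$ and $J$ by
\[
\hat u_B(k)=\frac{\sqrt{1+2\mu/k^2}-1}{2\rho},\qquad
\hat J(k)=\frac{k^2+\mu-\sqrt{k^4+2\mu k^2}}{\mu}=\frac1{\pi\mu}\int_0^{2\mu}\frac{\sqrt{t(2\mu-t)}}{k^2+t}\,dt .
\]
A direct calculation gives
\begin{equation}\label{eq:J}
k^2\hat u_B=4\pi(1-\hat J),\qquad \rho k^2\hat u_B^2=4\pi\hat J .
\end{equation}
The integral representation shows that $J$ is a superposition of Yukawa potentials. Thus $J$ is a probability density, and $J(x)=\rho|x|^{-1}+O(\xi^{-3})$. The function $w=|x|^{-1}-u_B$ solves $-\Delta w=4\pi J$. Hence, for $|x|\le2\xi$ and $j\ge1$,
\begin{equation}\label{eq:w}
|w|\le C\xi^{-1},\qquad w'(|x|)=-2\pi\rho+O(|x|\xi^{-3}),\qquad |\nabla^jw|\le C_j\rho|x|^{1-j}.
\end{equation}
Finally, $\mathcal R_B=|x|^{-4}-|\nabla u_B|^2$ gives the usual Lee-Huang-Yang integral
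\begin{equation}\label{eq:LHY}
\int\mathcal R_B=\int\Big(\frac{16\pi^2}{k^2}-k^2\hat u_B^2\Big)\frac{dk}{(2\pi)^3}=4\pi\frac{128}{15\sqrt\pi}\sqrt\rho .
\end{equation}

\section{Reformulation on the torus}

Let $E_N=E_N(v)$ be the ground state energy on the torus $\Lambda=(\R/L\mathbb Z)^3$, and let $\rho=N/L^3$. Recall that the infimum is the same with and without the requirement of symmetry. Put
\[
e_{\rm W}(\rho)=4\pi\rho\Big(1+\frac{128}{15\sqrt\pi}\sqrt\rho+8\Big(\frac{4\pi}3-\sqrt3\Big)\rho\log\rho\Big).
\]
In the next two theorems $a=1$, the constants depend only on $R$, and $L\ge L_0(\rho,R)$.

\begin{theorem}\label{thm:lower}
If $v$ is bounded and $\rho\le c$, then $E_N/N\ge e_{\rm W}(\rho)-C\rho^2$.
\end{theorem}

Let $\tilde v$ be the multiple of $\one_{2R\le|x|\le3R}$ that has scattering length $1$. It exists because the scattering length of such multiples increases continuously from $0$ to $3R$.

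\begin{theorem}[Comparison of potentials]\label{thm:comp}
If $v$ satisfies Assumption~\ref{as:v} and $\rho\le c$, then $E_N(v)\le E_N(\tilde v)+CN\rho^2$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The energy for $v$ is at least the energy for $\min(v,M)$. By monotone convergence in the variational principle, the scattering length of $\min(v,M)$ tends to $a$ as $M\to\infty$. The lower bound therefore follows from Theorem~\ref{thm:lower} by scaling. The upper bound follows from Theorem~\ref{thm:comp} and \cite[Theorem~1]{BOSS} applied to $\tilde v$, which depends only on $R$.
\end{proof}

\section{Strategy of the proof and the parameters}

Let $\Psi>0$ be the ground state. As in \cite{FS1}, the lower bound starts by completing a square. We do this in the kinetic energy and without localizing to boxes. The square is $\sum_j|\nabla_j\log\Psi+F_j+G_j|^2$. Here $F$ is the force of a Jastrow factor \cite{Ja} with the long range tail of Reatto and Chester \cite{RC}, and $G$ is the force of a three-body factor of the kind used in \cite{CC}. What remains is an explicit function of the configuration, whose expectation must be computed in the unknown measure $\Psi^2$.

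Three ingredients make this possible. First, the eigenvalue equation gives pointwise bounds on all reduced densities (Section~\ref{sec:apriori}). Second, an integration by parts in one particle expresses a correlation function through higher ones, with an error controlled by the square (Section~\ref{sec:corr}). This is a form of Stein's method \cite{St}. It is effective at distances much shorter than $\xi$, where Wu's term arises (Section~\ref{sec:short}). Third, near the healing length the rare large density fluctuations cannot be treated as a perturbation. There we truncate the fluctuation and use that $J\ge0$ (Section~\ref{sec:long}).

There are two small parameters: the truncation level $\eta$, and a power of two $\kappa$, which defines the length $\ell=\kappa\xi$ separating short from long distances. We choose $\eta$ first and then $\kappa$, both depending only on $R$. After that $\rho$ is taken small and $L$ large. Constants $C$, and those implicit in $\lesssim$, do not depend on $\eta$, $\kappa$, $\rho$, $L$ or $\|v\|_\infty$. Constants $C_\kappa$ may depend on $\kappa$ and $\eta$.

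A \emph{scale} is a power of two between a fixed small constant and $\xi$. For a scale $r$ we set
\[
\theta_r=\rho r^2,\quad \sigma_r=(\rho r^3)^{-1/2},\quad \bar\sigma_r=\min(1,\sigma_r),\quad \hat\sigma_r=\max(1,\sigma_r),\quad \lambda_r=1+\log(\xi/r),
\]
and $\omega_r(x)=r^{-3}\jb{x/r}^{-4}$, where $\jb x=(1+x^2)^{1/2}$. We often use
\[
\theta_r\sigma_r^2=r^{-1},\qquad \theta_r\hat\sigma_r\lesssim\theta_r^{1/2},\qquad r^2\bar\sigma_r^2\le\rho^{-2/3}.
\]

Fix a smooth radial $\chi$ with $\one_{|x|\le1}\le\chi\le\one_{|x|\le2}$. Let $P_r$ be the Fourier multiplier $\chi(rk)$ and $p_r$ its kernel. Put $Q_r=P_r-P_{2r}$ for $r<\xi$, and $Q_\xi=P_\xi$. A function $\K(x_1,\dots,x_n)$ \emph{has scales} $(r_1,\dots,r_n)$ if $\hat\K$ is supported in $\{|k_i|\le C/r_i\}$. It is then a superposition of tensor products of translates of the $p_{r_i/C}$, with total weight $\|\K\|_1$. Changing a scale by a bounded factor changes our bounds by a bounded factor, and we do so without comment.

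Kernels on $\R^3$ are transferred to $\Lambda$ by restricting their Fourier transforms to the dual lattice. The zero mode is dropped for $u_B$ and for the function $U$ below. The stated decay estimates then hold with the distance of the torus. Integrals and $L^1$ norms of translation invariant kernels are taken with $x_1=0$ fixed.

\section{A priori bounds on the densities}\label{sec:apriori}

\begin{lemma}\label{lem:mu}
For any $v$ as in Assumption~\ref{as:v} and $n\le N$ we have $E_n-E_{n-1}\le C\rho$.
\end{lemma}
\begin{proof}
Following \cite{Dy}, multiply the ground state of $n-1$ particles by $\min(1,(d/R-1)_+)$, where $d$ is the distance from a new particle to the nearest old one. The new particle does not interact. The squared norm is at least $L^3-Cn$, and the quadratic form of $H_n-E_{n-1}$ is at most $Cn$.
\end{proof}

In the rest of this section $v$ is bounded. The normalized ground state $\Psi>0$ is then symmetric, translation invariant, and in $W^{2,p}$ for all $p<\infty$. Let $\E$ denote expectation with respect to $\Psi^2$, and let $\nu=\sum_j\delta_{x_j}$ and $V_i=\sum_{j\ne i}v(x_i-x_j)$. For $x\in\Lambda^k$ put
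\[
\E_xZ=\frac{N!}{\rho^k(N-k)!}\int Z\,\Psi(x,x_{k+1},\dots,x_N)^2\,dx_{k+1}\cdots dx_N,\qquad g_k(x)=\E_x1 .
\]
We call $x_1,\dots,x_k$ the \emph{marked} particles. Under $\E_x$, the measure $\nu$ consists of the unmarked ones. Note that $\E_0$, with one particle marked at the origin, is a probability.

The next lemma is a weighted version of the inequality of M.~and T.~Hoffmann-Ostenhof \cite{HO}.

\begin{lemma}\label{lem:sub}
Let $\sigma_r\le1$, and let $Y>0$ be a Lipschitz function of the unmarked particles with $\sum_j|\nabla_jY|^2\lesssim r^{-2}Y^2$. Then $\phi(x)=(\E_xY^2)^{1/2}$ satisfies $\phi^2\le C^ke^{r^2\Delta}\phi^2$. For fixed $k\ge2$ we also have $\phi\le C\|\phi\|_\infty f(x_1-x_2)$.
\end{lemma}
\begin{proof}
Test the eigenvalue equation with $Y^2\Psi$ in the unmarked variables. Use $H_{N-k}\ge E_{N-k}$ and Lemma~\ref{lem:mu}, and discard the interactions of the marked particles other than $v(x_1-x_2)$. With the Cauchy-Schwarz inequality this gives
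\[
\big(-\Delta+v(x_1-x_2)\big)\phi\le C(k\rho+r^{-2})\phi .
\]
Hence $\phi\le C^ke^{r^2\Delta}\phi$, and the first claim follows from Jensen's inequality. For $|y|\le2R$ the function $h(y)=f(y)(2-y^2/4R^2)$ satisfies $(-2\Delta+v)h\ge R^{-2}h$, because $f$ is non-decreasing. Moreover $h\ge\frac12$ for $|y|=2R$. Since $C(k\rho+r^{-2})<R^{-2}$, the maximum principle gives $\phi\le2\|\phi\|_\infty h(x_1-x_2)$ for $|x_1-x_2|\le2R$. Outside this set $f\ge\frac12$.
\end{proof}

\begin{lemma}\label{lem:dens}
We have $g_k\le C^k$ for $k\le\xi^{1/2}$. For fixed $k$, and any $i\ne j$ and $i'\ne j'$,
\begin{equation}\label{eq:gk}
g_k\lesssim f(x_i-x_j)f(x_{i'}-x_{j'}).
\end{equation}
If $\sigma_r\le1$, then $n_r=1+\rho^{-1}\omega_r*\nu$ has bounded moments of each order, and $\mathbb P(n_r(0)>C)\le Ce^{-1/\sigma_r}$.
\end{lemma}
\begin{proof}
Let $\omega=\xi^3\omega_\xi$, $S=\nu(\omega)$ and $Y=(S-\omega(x_1)+\xi)^{k/2}$, with $k\le\xi^{1/2}$. Then $Y$ does not depend on $x_1$, we have $\sum_j|\nabla_jY|^2\lesssim\rho Y^2$, and $Y^2$ is comparable to $(S+\xi)^k$. Testing the eigenvalue equation with $\omega(x_1)Y^2\Psi$ and using Lemma~\ref{lem:mu}, we find
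\begin{equation}\label{eq:remove}
\int\omega(x_1)Y^2\big(|\nabla_1\Psi|^2+V_1\Psi^2\big)\le C\rho\,\E\,\omega(x_1)Y^2 .
\end{equation}

Divide $\Lambda$ into cubes of side $l\approx\epsilon\rho^{-1/3}$. If a cube $Q$ contains $y$, then
\[
\int_Q\big(|\nabla\phi|^2+v(\cdot-y)\phi^2\big)\ge cl^{-3}\int_Q\phi^2 .
\]
Indeed, $Q$ contains an octant of the ball of radius $2R$ around $y$. The variational principle for $a$, applied along rays as in \cite{Dy,LY}, bounds the left side below by $c\int\phi^2$ over the part of this octant where $|x-y|\ge R$. The Sobolev-Poincar\'e inequality on $Q$ then gives the claim.

Thus in \eqref{eq:remove} a particle that shares its cube has energy at least $c\epsilon^{-3}\rho$. The particles that are alone in their cubes contribute at most $C\epsilon^{-3}\xi$ to $S$. Summing over the particles and fixing $\epsilon$ small, we get $\E\,S(S+\xi)^k\le C\xi\,\E(S+\xi)^k$. By induction, $\E S^k\le(C\xi)^k$.

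Lemma~\ref{lem:sub} with $Y=1$ and $r=\xi$, together with H\"older's inequality, now gives $g_k\le C^k\E(S/\xi)^k\le C^k$. The second part of that lemma gives \eqref{eq:gk}. Finally, expanding in the $g_j$ shows that $\E n_r^k\le(C+k\sigma_r^2)^k$. The tail bound follows by taking $k=\lfloor1/\sigma_r\rfloor$.
\end{proof}

\section{Comparison of potentials}

Multiplying a state by a Jastrow factor changes its norm by an extensive amount. We avoid this by deleting particles at random, as in Mat\'ern's hard core process \cite{Ma}.

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
Let $\tilde f$ be the scattering solution of $\tilde v$. The function $r\tilde f(r)$ is convex and equals $r-1$ for $r\ge3R$, and $\tilde f$ is constant for $r\le2R$. Hence $\tilde f\ge\frac12$ and $f\le\tilde f$, with equality for $|x|\ge3R$. Put $\zeta=(f/\tilde f)^2$, and let $\Psi$ be the ground state for $\tilde v$.

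Given a configuration, join each pair of particles independently with probability $1-\zeta(x_i-x_j)$. Let $\pi(S)$ be the probability that $S$ is the set of isolated particles. For $i\in S$ we have
\[
\pi(S)=Z_i\,\pi_i(S),\qquad Z_i=\prod_{j\ne i}\zeta(x_i-x_j),
\]
where $\pi_i(S)$ does not depend on $x_i$ and $\sum_{S\ni i}\pi_i(S)=1$. Use $\sqrt{\pi(S)}\,\Psi$ as a trial function in the variables of $S$, with the others fixed. Integrating and summing over $S$ gives
\begin{equation}\label{eq:thin}
\E\sum_S\pi(S)E_{|S|}(v)\le\sum_i\int\Big(|\nabla_i(\sqrt{Z_i}\,\Psi)|^2+\tfrac12V_iZ_i\Psi^2\Big),
\end{equation}
where $V_i$ is formed with $v$. Since $g_2\le C$, the expected number of deleted particles is at most $CN\rho$. By Lemma~\ref{lem:mu}, the left side is therefore at least $E_N(v)-CN\rho^2$.

On the right side fix all variables except $x=x_i$. Let $h_j=\min(f(x-x_j)/f(3R),1)$ and $h=\prod_{j\ne i}h_j$, and define $\tilde h_j$ and $\tilde h$ in the same way from $\tilde f$. Writing $\Psi=\tilde h\phi$, we have $\sqrt{Z_i}\,\Psi=h\phi$. The scattering equation gives
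\[
\int\big(|\nabla(h\phi)|^2+\tfrac12V_ih^2\phi^2\big)
=\int h^2|\nabla\phi|^2+\frac{f'(3R)}{f(3R)}\sum_j\int_{|x-x_j|=3R}h^2\phi^2-\sum_{j\ne l}\int\frac{\nabla h_j\cdot\nabla h_l}{h_jh_l}h^2\phi^2 .
\]
The same identity holds for $\tilde v$ and $\tilde h$, with the same positive coefficient in front of the surface integrals. Since $h\le\tilde h$, the first two terms are smaller for $v$ than for $\tilde v$. The last term is bounded by $C\sum_{j\ne l}\int|\nabla h_j||\nabla h_l|\Psi^2$, and its expectation is $O(\rho^2)$ because $g_3\le C$. The same is true for $\tilde h$. Thus the right side of \eqref{eq:thin} is at most $E_N(\tilde v)+CN\rho^2$.
\end{proof}

\section{Completing the square}

From here on $v$ is bounded.

\subsection{Wick products}

Let $X=\nu/\rho-1$. The Wick product $\W=\wick{X(h_1)\cdots X(h_n)}$ is obtained by expanding the product and summing only over distinct particles, as for multiple Poisson integrals \cite{LP}. We write $\W_i$ if the factor $X(h_i)$ is omitted, and $\W^{(j)}$ if particle $j$ is omitted. Then
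\begin{equation}\label{eq:wick}
\W=\frac1\rho\sum_jh_1(x_j)\W_1^{(j)}-\W_1\int h_1,\qquad
\W=\W^{(j)}+\frac1\rho\sum_ih_i(x_j)\W_i^{(j)} .
\end{equation}
For two Wick products we have the product formula
\begin{equation}\label{eq:prod}
\E_x\W\W'=\sum_M\int\prod_{(i,j)\in M}\frac{h_i(y_{ij})h_j'(y_{ij})}{\rho}\;\E_{x,y}\W_M\,dy .
\end{equation}
Here $M$ runs over the partial matchings between the factors of $\W$ and those of $\W'$, and $\W_M$ is the Wick product of all unmatched factors.

The centered correlation functions are $\tg_n=\E\wick{X^{\otimes n}}$. They are bounded, and $\tg_1=0$. Since $\nu/\rho=X+1$,
\begin{equation}\label{eq:center}
\E_{x,y}\wick{X^{\otimes n}(z)}=\tg_{n+2}(x,y,z)+\tg_{n+1}(x,z)+\tg_{n+1}(y,z)+\tg_n(z),
\end{equation}
and similarly with one marked particle. We put
\[
A_n(r_1,\dots,r_n)=\|(P_{r_1}\otimes\dots\otimes P_{r_n})\tg_n\|_\infty .
\]
If $\K$ has scales $(r_1,\dots,r_n)$, then $|\int\K\tg_n|\le\|\K\|_1A_n(r_1/C,\dots,r_n/C)$.

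A random field $Z$ that is covariant under translations is called stationary. For such fields we write $\nn Z_p^p=\E|Z(0)|^p$ and $\langle Z,Z'\rangle=L^{-3}\E\int Z\cdot Z'$.

\subsection{The two-body and three-body kernels}

We define
\[
u=u_B+\chi(x/\xi)\big(u_0-|x|^{-1}\big),\qquad q=\big(1-\chi(x/2R)\big)(u-u_B),
\]
and split $u=U+\uc$ with $U=P_2(u_B+q)$. The function $q$ is a smooth cutoff of $\frac12|x|^{-2}+O(|x|^{-3})$ to the region $1\lesssim|x|\lesssim\xi$. For $|k|\le1$ we therefore have
\begin{equation}\label{eq:symb}
|\partial^\alpha\hat q|\lesssim(|k|+\xi^{-1})^{-1-|\alpha|},\qquad
|\partial^\alpha\hat U|\lesssim|k|^{-|\alpha|}\min\big(|k|^{-2},\xi|k|^{-1}\big),
\end{equation}
and $\hat q=\pi^2|k|^{-1}+O(|k|^{-1/2}+\xi^{-1}|k|^{-2})$. The core $\uc$ satisfies
\begin{equation}\label{eq:core}
|\nabla\uc|\,f\lesssim|\nabla f|\,\one_{|x|\le4R}+\jb x^{-10}.
\end{equation}
The core will always be accompanied by a factor $f$ from \eqref{eq:gk}. This is why our bounds do not depend on $\|v\|_\infty$.

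Write $U=\sum_sU_s$ with $U_s=Q_sU$. By \eqref{eq:symb}, for $s<\xi$ and $j\ge1$,
\[
|\nabla^jU_s|\lesssim s^{-1-j}\jb{x/s}^{-10},\qquad |\nabla^jU_\xi|\lesssim\xi^{-1-j}\jb{x/\xi}^{-2-j}.
\]
The kernel $\nabla U_\xi$ is not uniformly integrable. However, by Mikhlin's theorem on the torus \cite{Gr}, the operator $\A=\rho\nabla U*$ has norm $O(\xi^{-1})$ on $L^p$ for $1<p<\infty$.

Let $U_{ij}=U(x_i-x_j)$ and $\varepsilon(k)=k^2(1+2\rho\hat U(k))$. Since $\rho\hat q=O(\xi^{-1})$, this function is comparable to $k^2+|k|/\xi$. We introduce the symmetric, translation invariant kernels
\[
W=-2\sum_{\rm cyc}\nabla U_{12}\cdot\nabla U_{13},\qquad
\hat T=\frac{1-\chi(\ell k_1)\chi(\ell k_2)\chi(\ell k_3)}{\varepsilon(k_1)+\varepsilon(k_2)+\varepsilon(k_3)}\,\hat W,
\]
where $k_1+k_2+k_3=0$ and $\hat W=2\sum_{\rm cyc}k_2\cdot k_3\,\hat U(k_2)\hat U(k_3)$.

Decompose $T$ with the operators $Q_{r_1}\otimes Q_{r_2}\otimes Q_{r_3}$. In a non-zero piece the two smallest scales are comparable and at most $C\ell$. We denote a piece by $T_{r,t}$, where $r$ is its smallest and $t$ its largest scale. There are boundedly many pieces for each $(r,t)$. Let $T_r$ be the sum of all pieces with smallest scale $r$. It is symmetric and consists of $O(\lambda_r)$ pieces.

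\begin{lemma}\label{lem:T}
Label the variables so that $x_3$ has the scale $t$, and let $y=x_2-x_1$ and $z=x_3-x_1$. Then, for $i,j\le2$,
\[
|\nabla_y^i\nabla_z^jT_{r,t}|\lesssim r^{1-i}\jb{y/r}^{-10}\,t^{-3-j}\jb{z/t}^{-4-j}.
\]
\end{lemma}
\begin{proof}
If $t\lesssim r$, the symbol is smooth at scale $1/r$ and of size $r^4$. Otherwise let $\mathcal V(k)=k\hat U(k)$. Since $\mathcal V$ is odd,
\[
\tfrac12\hat W=\mathcal V(k_1)\cdot\mathcal V(k_2)+\mathcal V(k_3)\cdot\big(\mathcal V(k_2)-\mathcal V(k_2+k_3)\big).
\]
By \eqref{eq:symb} this is $O(r^2)$. Each $k_2$-derivative costs a factor $r$, and for $t<\xi$ each $k_3$-derivative costs a factor $t$. The same holds for $r^{-2}\hat T$, which proves the claim for $t<\xi$. For $t=\xi$ the only terms that are not smooth at $k_3=0$ come from $\mathcal V(k_3)\otimes k_3$ and $\varepsilon(k_3)$. They obey the symbol estimates of $r^4\xi|k_3|$, and this gives the decay $|z|^{-4-j}$.
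\end{proof}

In particular, with the labeling of the lemma,
\begin{equation}\label{eq:Tnorms}
\|\nabla^jT_{r,t}\|_1\lesssim r^{4-j},\quad \|\nabla T_{r,t}\|_\infty\lesssim t^{-3},\quad
\int|\nabla T_{r,t}|\,dx_i\lesssim1,\quad \big\||x_i-x_1|\nabla_iT_{r,t}\big\|_1\lesssim r^4 .
\end{equation}
Summing the second and third bounds over the pieces, we obtain for each $i$, when $h$ has scale $r$ and $\|h\|_1\le1$,
\begin{equation}\label{eq:Th}
\int|h(x_i)||\nabla T|\,dx_i\lesssim r^{-3}(1+\log_+r)^2\lesssim r^{-5/2}.
\end{equation}

\subsection{The energy identity}

For particle $j$ we set
\[
F_j=\sum_{i\ne j}\nabla u(x_j-x_i),\qquad G_j=\frac{\rho^2}2\int\nabla_1T(x_j,y,z)\,\wick{X(dy)X(dz)}^{(j)},
\]
and $\Theta_j=\nabla_j\log\Psi+F_j+G_j$. Under $\E_x$ the symbols $F,G,\Theta,V$ refer to the first marked particle. We write $G_s$ for the part of $G$ that comes from $T_s$. An integration by parts gives
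\begin{equation}\label{eq:identity}
E_N/N=\E_0|\Theta|^2+\E_0\big[\dv(F+G)-|F+G|^2+\tfrac12V\big].
\end{equation}

Let $m=P_\ell X$, and write $m=m_0+m_1$ with $m_0=\max(-\eta,\min(m,\eta))$. All errors will be measured by the finite number
\[
\D=1+\rho^{-2}\E_0|\Theta|^2+\rho^{-1}\nn m_4^4+\rho^{-1}\nn{m_1}_2^2+\max_{\sigma_r\le1}\sigma_r^{-4}\nn{P_rX}_4^4 .
\]
We write $o(\D)$ for a quantity whose absolute value is at most
\[
C\kappa^c\D+C_\kappa\rho^c\D+C_\kappa\D^{1-c}
\]
for some $c>0$. For any $\epsilon>0$ such a quantity is at most $\epsilon\D+C_{\kappa,\epsilon}$, if first $\kappa$ and then $\rho$ is small.

\section{Bounds on the correlation functions}\label{sec:corr}

\subsection{Absolute bounds}

\begin{lemma}\label{lem:abs}
Let $h_i$ be translates of $p_{r_i}$, let $\W=\wick{X(h_1)\cdots X(h_n)}$, and let $x\in\Lambda^k$, where $n$ and $k$ are bounded.

{\rm(a)} If $|I|\le4$, then
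\[
\E_x|\W|\lesssim f(x_1-x_2)^2\prod_{i\in I}\D^{1/4}\bar\sigma_{r_i}.
\]
The factor $f^2$ is absent if $k<2$. One of the $h_i$ with $i\in I$ may instead be a translate of a component of $\xi^{-1}\nabla U_\xi$, with $r_i=\xi$.

{\rm(b)} If $|I|\le2$, then $(\E_x\W^2)^{1/2}\lesssim\prod_i\hat\sigma_{r_i}\prod_{i\in I}\D^{1/4}\bar\sigma_{r_i}$.

{\rm(c)} Let $n\in\{2,3\}$ and $Z(z)=\int\K(\cdot-z)\wick{X^{\otimes n}}$, where $\K$ has scale $s$ in all variables and $\|\K\|_1\le1$. Then
\[
\nn{P_rZ}_2^2\lesssim A_{2n}(s,\dots,s)+\sigma_r^2(\D^{1/4}\sigma_s)^{2n-2}.
\]
\end{lemma}
\begin{proof}
Let $h$ be one of the $h_i$, centered at $y$, with scale $r$ and $\sigma_r\le1$. We first show that
\begin{equation}\label{eq:cond4}
\E_xX(h)^4\lesssim\D\sigma_r^4f(x_1-x_2)^2 .
\end{equation}
Since $|\nabla h|^2\lesssim r^{-5}\omega_r(\cdot-y)$, the weight $Y=X(h)^2+\sigma_r^2n_r(y)$ is admissible in Lemma~\ref{lem:sub}. Removing $k$ particles changes $X(h)$ by $O(\sigma_r^2)$. Hence $\E_xY^2\lesssim\E\,Y^2\prod_in_r(x_i)$. By Lemma~\ref{lem:dens} this is at most $C\E Y^2+Ce^{-c/\sigma_r}\lesssim\D\sigma_r^4$. For $h=\xi^{-1}\nabla U_\xi$ we use here the boundedness of $\xi\A$ on $L^4$ and $L^8$. The second part of Lemma~\ref{lem:sub} supplies the factor $f^2$.

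For (a), a factor with $i\notin I$ or $\sigma_{r_i}>1$ is removed by the first formula in \eqref{eq:wick}. This costs a constant and one more marked particle. The Wick product of the remaining factors, at most four, is a sum over partitions of their indices. A block $\{i\}$ contributes $X(h_i)$, and a larger block $B$ contributes a multiple of $\rho^{-|B|}\nu(\prod_{i\in B}h_i)$. We have $\|h_i\|_2^2\lesssim\rho\sigma_{r_i}^2$ and $\|h_i\|_\infty\lesssim\rho\sigma_{r_i}^2$. So by \eqref{eq:gk} the fourth moment of a larger block is at most $Cf^2\prod_{i\in B}\sigma_{r_i}^4$. Now use \eqref{eq:cond4} and H\"older's inequality.

Part (b) follows from \eqref{eq:prod} and (a), since $\rho^{-1}\|h_ih_j\|_1\lesssim\sigma_{r_i}\sigma_{r_j}$.

For (c) we may assume that $\K$ is a tensor product, and we use \eqref{eq:prod} again. The empty matching gives $A_{2n}$. In any other matching, one pair contributes $\rho^{-1}\|p_r\|_\infty\lesssim\sigma_r^2$ after the average over translations. Each of the other $2n-2$ factors contributes at most $C\D^{1/4}\sigma_s$.
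\end{proof}

\begin{lemma}\label{lem:G}
{\rm(a)} We have $\E_0|G_s|^2\lesssim\rho^2\lambda_s^2\D$.

{\rm(b)} We have $\E_{x_1,x_2,x_3}|G|\lesssim f(x_2-x_3)^2\big(\rho\lambda_1^2\D+|\nabla_1T(x_1,x_2,x_3)|\big)$. With fewer marked particles the bound is $C\rho\lambda_1^2\D$.

{\rm(c)} Let $s\lesssim r$ and $\sigma_r\le1$. There is a stationary matrix field $\mathcal S$ with $\nn{\mathcal S}_2\lesssim\rho s\lambda_s\D^{1/2}$ such that $\rho^{-1}\sum_jY(x_j)\cdot(G_s)_j=\int\nabla Y:\mathcal S$ for all vector fields $Y$ of scale $r$.
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{eq:Tnorms} and Lemma~\ref{lem:abs}(b), because $\rho^2s^3\sigma_s^2=\rho$.

For (b), separate the marked particles in $G$ by \eqref{eq:wick}. The term containing neither $x_2$ nor $x_3$ is bounded by Lemma~\ref{lem:abs}(a). The terms containing one of them are bounded by the third estimate in \eqref{eq:Tnorms}. The term containing both is $\nabla_1T$.

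For (c), symmetry gives
\[
\frac1\rho\sum_jY(x_j)\cdot(G_s)_j=\frac{\rho^2}6\int\sum_{i=1}^3Y(x_i)\cdot\nabla_iT_s\,\wick{X^{\otimes3}}-\frac{\rho^2}2\int\dv Y(x_1)\,T_s\,\wick{X(x_2)X(x_3)} .
\]
Every piece of $T_s$ satisfies $\sum_i\nabla_iT_{s,t}=0$. We may therefore replace $Y(x_i)$ by $Y(x_i)-Y(x_1)$, and write this difference as an integral of $\nabla Y$ along a segment. By \eqref{eq:Tnorms}, both terms then pair $\nabla Y$ with a field $P_rZ$ as in Lemma~\ref{lem:abs}(c), with a kernel of norm $O(\rho^2s^4\lambda_s)$. For a kernel of norm one, Lemma~\ref{lem:abs} gives $\nn{P_rZ}_2\lesssim\D^{1/2}\sigma_s^2$, for $n=2$ and for $n=3$.
\end{proof}

\subsection{Integration by parts}

Let $r_1\le\dots\le r_n$. We write $\bigotimes_iP_{r_i}$ as $\bigotimes_iP_\xi$ plus the telescoping sum of $\bigotimes_iP_{r_i\vee r}-\bigotimes_iP_{r_i\vee2r}$ over $r_1\le r<\xi$. Each difference is a sum of tensor products that contain a factor $Q_r$. By translation invariance it annihilates $\tg_n$ unless $r\gtrsim r_2$. Hence
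\begin{equation}\label{eq:tele}
A_n(r_1,\dots,r_n)\lesssim A_n(\xi,\dots,\xi)+\sum_{r\gtrsim r_2}a_n(r;r\vee r_3,\dots,r\vee r_n).
\end{equation}
Here $a_n(r;r_3,\dots,r_n)$ is the supremum of $|\int\tg_n\,h_1\otimes\dots\otimes h_n|$, where $h_1$ is a translate of the kernel of $Q_r$ and, for $j\geq2$, $h_j$ is a translate of $p_{r_j}$, with $r_2\approx r$.

We can write $h_1=r\dv\bh$, where $\bh$ has scale $r$ and $\|\bh\|_1\lesssim1$. Let $\W=\wick{X(h_2)\cdots X(h_n)}$. Integrate by parts in $\int h_1(x)\E_x\W\,dx$, insert $\nabla\log\Psi=\Theta-F-G$, and use \eqref{eq:wick}. This gives
\begin{equation}\label{eq:ibp}
\int\tg_n\,h_1\otimes\dots\otimes h_n=2\Big(\mathsf M+\sum_{j\ge2}\mathsf P_j+\mathsf R\Big),
\end{equation}
where
\begin{align*}
\mathsf M&=\rho r\iint\bh(x)\cdot\nabla u(x-y)\,\E_{x,y}\W,\\
\mathsf P_j&=r\iint\bh(x)\cdot\nabla u(x-y)h_j(y)\,\E_{x,y}\W_j,\\
\mathsf R&=r\int\bh(x)\cdot\E_x\big[(G-\Theta)\W\big].
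\end{align*}

In $\mathsf M$ we insert $u=\sum_sU_s+\uc$. For $U_s$ we use \eqref{eq:center}, where the two terms that do not depend on $y$ drop out. For $s\le r$ and for $\uc$, we replace $\bh(x)$ by $\frac12(\bh(x)-\bh(y))$ in the terms that are symmetric in $x$ and $y$. This gains a factor $|x-y|/r$. We obtain
\begin{equation}\label{eq:M}
|\mathsf M|\lesssim\theta_rA_n(r,r_2,\dots,r_n)+\rho\sum_{s<\xi}s(r\wedge s)A_{n+1}(r\wedge s,s,r_2,\dots,r_n)+\mathsf M_\xi+\mathsf M_{\rm c}.
\end{equation}
The last two terms come from $U_\xi$ and $\uc$. For the first of them write $\nabla U_\xi=p_{\xi/2}*\nabla U_\xi$ to separate the variables. Lemma~\ref{lem:abs}(a) then gives, with $r_1=r$,
\begin{equation}\label{eq:Mfar}
\mathsf M_\xi\lesssim\D\rho r\xi\sigma_\xi\prod_{i\in I}\bar\sigma_{r_i}\quad(|I|\le3),\qquad
\mathsf M_{\rm c}\lesssim\D\rho\prod_{i\in I}\bar\sigma_{r_i}\quad(1\notin I,\ |I|\le4).
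\end{equation}

Next let $\mathsf w$ be the bound on $(\E_x\W^2)^{1/2}$ from Lemma~\ref{lem:abs}(b), with $I$ consisting of the last two indices (or the only one). We claim that
\begin{equation}\label{eq:R}
|\mathsf R|\lesssim\rho r\lambda_r^2\D^{1/2}\mathsf w .
\end{equation}
For $\Theta$, and for the $G_s$ with $s\ge r$, this is the Cauchy-Schwarz inequality and Lemma~\ref{lem:G}(a). The same argument covers all $G_s$ if $r\le\xi^{9/10}$, since then $\lambda_r\approx\lambda_1$.

If $s<r$ and $r>\xi^{9/10}$, the contribution of $G_s$ is $r\rho^{-1}\E\sum_j\bh(x_j)\cdot(G_s)_j\W^{(j)}$. We replace $\W^{(j)}$ by $\W$ using \eqref{eq:wick}. The corrections gain a factor $\sigma_r\le\xi^{-1/3}$ in the Cauchy-Schwarz estimate, which compensates the logarithms. The main term is at most $C\rho s\lambda_s\D^{1/2}\mathsf w$ by Lemma~\ref{lem:G}(c). Summing over $s<r$ proves \eqref{eq:R}.

For $n=2,3,4,5$ we define, respectively,
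\[
\Pi=1,\qquad \sigma_{r_3},\qquad \sigma_{r_3}\sigma_{r_4},\qquad \hat\sigma_{r_3}\sigma_{r_4}\sigma_{r_5}.
\]
Then $\mathsf w\lesssim\D^{1/2}\hat\sigma_r\Pi$, and \eqref{eq:R} implies
\begin{equation}\label{eq:R2}
|\mathsf R|\lesssim\D r^{-1}\lambda_r^2\theta_r^{1/2}\Pi\lesssim\D r^{-1}\theta_r^{1/3}\Pi .
\end{equation}

\begin{lemma}\label{lem:first}
For $2\le n\le5$ and $r_1\le\dots\le r_n$ we have $A_n(r_1,\dots,r_n)\lesssim\D\,r_2^{-1}\Pi$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:abs}(a) bounds the first term in \eqref{eq:tele}. Since $\Pi$ decreases in the scales, it suffices to show that $a_n\lesssim\D r^{-1}\Pi$.

Let $I$ consist of the last two indices in $\{3,\dots,n\}$, or of all of them if there are fewer. Then $\prod_{i\in I}\bar\sigma_{r_i}\le\Pi$. Apply Lemma~\ref{lem:abs}(a) to each term in \eqref{eq:M}, using the indices in $I$ and at most two others. We find
\[
|\mathsf M|\lesssim\D\Pi\Big(\theta_r\sigma_r^2+\rho\sigma_r\sum_{s\le\xi}s(r\wedge s)\sigma_s+\rho\Big)\lesssim\D r^{-1}\Pi .
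\]
By \eqref{eq:core} we have $\int|\nabla u(x-y)|f(x-y)|h_j(y)|\,dy\lesssim r_j^{-2}$. If $j\notin I$, this gives $|\mathsf P_j|\lesssim\D rr_j^{-2}\Pi$. If $j\in I$, we use the index $2$ in place of $j$. This costs a factor $\sigma_r/\sigma_{r_j}=(r_j/r)^{3/2}$. In both cases $|\mathsf P_j|\lesssim\D r^{-1}\Pi$. The term $\mathsf R$ is bounded by \eqref{eq:R2}.
\end{proof}

We also need to know that a pair, however close, has little effect on the density at a large distance. Call $\phi$ \emph{admissible} if $\|\phi f\|_1+\|\phi f\|_2\lesssim1$.

\begin{lemma}\label{lem:pair}
If $\phi$ is admissible and $h$ is a translate of $p_r$, then
\[
\Big|\int\phi(y)\,\E_{0,y}X(h)\,dy\Big|\lesssim A_*(r):=\min(1,\D r^{-1/6}).
\]
The same bound holds for $\int\K(y,z)\E_{0,y}X(dz)\,dy$ if $\K$ has scale $r$ in $z$ and $|\K|\le\phi(y)\omega_r(z)$.
\end{lemma}
\begin{proof}
The second statement follows from the first by superposition. The bound by a constant follows from \eqref{eq:gk}. For $r\ge\xi^{3/4}$ the claim is Lemma~\ref{lem:abs}(a). By telescoping, it is thus enough to prove the bound $C\D r^{-1/2}$ when $h=r\dv\bh$ is a translate of the kernel of $Q_r$ and $r\le\xi^{3/4}$. In that case the integral equals
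\[
2r\iint\phi(y)\,\bh(z)\cdot\E_{z,0,y}[F+G-\Theta]\,dy\,dz .
\]
The two marked particles in $F$ contribute $O(r^{-1})$, by \eqref{eq:gk} and \eqref{eq:core}. The unmarked ones contribute at most $C\D\rho r\sum_ss\bar\sigma_s\lesssim\D r\rho^{2/3}$, by Lemma~\ref{lem:abs}(a). By Lemma~\ref{lem:G}(b) and \eqref{eq:Th}, the contribution of $G$ is at most $Cr(\rho\lambda_1^2\D+r^{-5/2})$.

After a translation, the term with $\Theta$ is $-2r\E_0[\Theta\cdot Z]$, where $Z=\rho^{-2}\sum_{i\ne j}\bh(-x_i)\phi(x_j-x_i)$. Expanding the square and using \eqref{eq:gk}, we get
\begin{equation}\label{eq:Z}
\E_0|Z|^2\lesssim1+\rho^{-2}r^{-3}.
\end{equation}
This term is therefore at most $C\D^{1/2}(\rho r+r^{-1/2})$. All four contributions are $O(\D r^{-1/2})$.
\end{proof}

We now insert these bounds into \eqref{eq:ibp} once more. In \eqref{eq:g2} we regard $\tg_2$ as a function of $x_1-x_2$.

\begin{lemma}\label{lem:second}
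We have
\begin{align}
\|Q_r(\tg_2+2U)\|_\infty&\lesssim\D r^{-1}\big(r^{-1/6}+\theta_r^{1/3}\big)\qquad(r<\xi),\label{eq:g2}\\
A_3(r_1,r_2,r_3)&\lesssim\D r_2^{-1}r_3^{-1/6}\qquad(r_1\le r_2\le r_3),\label{eq:g3}\\
A_4(r,r,r,r)&\lesssim\D\theta_r^{9/8}\sigma_r^4 .\label{eq:g4}
\end{align}
\end{lemma}
\begin{proof}
We use \eqref{eq:ibp} with $n=2$, with $n=3$, and with $n=4$ and $r_3=r_4=r$. In these three cases Lemma~\ref{lem:first} gives
\[
A_{n+1}(r\wedge s,s,r_2,\dots,r_n)\lesssim\D(r\wedge s)^{-1}\hat\sigma_r\Pi\,\sigma_{r\vee s}/\sigma_r .
\]
Since $\sum_ss\sigma_{r\vee s}\lesssim r\sigma_r$, it follows from \eqref{eq:M} and \eqref{eq:Mfar} that
\begin{equation}\label{eq:M2}
|\mathsf M|\lesssim\D r^{-1}\theta_r^{1/2}\Pi+\mathsf M_\xi .
\end{equation}
For $n=2,3$ we have $\mathsf M_\xi\lesssim\D\rho r\xi\sigma_\xi\bar\sigma_r^2\lesssim\D r^{-1}\xi^{-1/6}$. For $n=4$ we have $\mathsf M_\xi\lesssim\D\rho r\xi\sigma_\xi\sigma_r^3\lesssim\D\theta_r^{5/4}\sigma_r^4$. If $r_j\approx r$, the part of $\mathsf P_j$ that contains $U_s$ has a kernel of scale $r\wedge s$ in $x$ and $y$, with norm $O(rs(r\vee s)^{-3})$. The part that contains $\uc$ has total weight $O(r^{-2})$.

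\emph{Proof of \eqref{eq:g2}.} Take $h_2$ to be a translate of $p_{r/2}$, so that the left side of \eqref{eq:ibp} is a value of $Q_r\tg_2$. In $2\mathsf P_2$, the term with $u$ replaced by $U$ and $g_2$ by $1$ is the corresponding value of $-2Q_rU$. The rest of $\mathsf P_2$ is at most
\[
Cr^{-2}+C\D\sum_s\frac{rs}{(r\vee s)^3(r\wedge s)}\lesssim\D r^{-3/2}.
\]
Together with \eqref{eq:R2} and \eqref{eq:M2} this proves \eqref{eq:g2}.

\emph{Proof of \eqref{eq:g3}.} By \eqref{eq:tele} it suffices to show that $a_3\lesssim\D r^{-1}r_3^{-1/6}$. For $\mathsf M$ this follows from \eqref{eq:M2}, since $\theta_r^{1/2}\sigma_{r_3}\le r_3^{-1/2}$. For fixed $x$ the function $r_j^2\nabla u(-y)h_j(x+y)$ of $y$ is admissible. Lemma~\ref{lem:pair} therefore gives
\[
|\mathsf P_2|+|\mathsf P_3|\lesssim r^{-1}A_*(r_3)+rr_3^{-2}A_*(r)\lesssim\D r^{-1}r_3^{-1/6}.
\]
By \eqref{eq:R2} we have $|\mathsf R|\lesssim\D r^{-1}\lambda_r^2r_3^{-1/2}$, which is enough if $r_3\ge\xi^{1/2}$. If $r_3<\xi^{1/2}$, we note that the part with $\Theta$ has no factor $\lambda_r^2$. In the part with $G$ we expand $\W$ by the first formula in \eqref{eq:wick}. Lemma~\ref{lem:G}(b) and \eqref{eq:Th} then bound it by $Cr(\rho\lambda_1^2\D+r_3^{-5/2})\lesssim\D r^{-1}r_3^{-1/2}$.

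\emph{Proof of \eqref{eq:g4}.} The right side is at least $1$ if $r\le\xi^{1/3}$, so we assume $r>\xi^{1/3}$. By \eqref{eq:tele} it suffices to bound $a_4$ by $C\D r^{-1}\sigma_r^2\theta_r^{1/8}$. For $\mathsf M$ and $\mathsf R$ this was done above. By \eqref{eq:center} and Lemma~\ref{lem:first},
\[
|\mathsf P_j|\lesssim\D r^{-2}\sigma_r^2+\D\sum_s\frac{rs}{(r\vee s)^3}\Big(\frac{\sigma_r^2}{r\wedge s}+\frac{\sigma_r+1}r\Big)
\lesssim\D\frac{\sigma_r^2}r\Big(\frac{\log r}r+\theta_r^{1/2}\Big).
\]
Finally, $r^{-1}\log r\lesssim\xi^{-1/4}\lesssim\theta_r^{1/8}$.
\end{proof}

Write $(P_rX)^4$ as its Wick product plus terms with coinciding particles. The latter have expectation $O(\sigma_r^4\D^{1/2})$ by Lemma~\ref{lem:abs}(a). Hence \eqref{eq:g4} gives
\begin{equation}\label{eq:L4}
\nn{P_rX}_4^4\lesssim\sigma_r^4\big(\D^{1/2}+\theta_r^{9/8}\D\big)\qquad(\sigma_r\le1).
\end{equation}

\section{The energy at short distances}\label{sec:short}

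\begin{proposition}\label{prop:short}
We have $E_N/N=e_{\rm W}(\rho)+\E_0|\Theta|^2-\langle m,|\A m|^2\rangle+\rho^2o(\D)$.
\end{proposition}

The following lemma takes care of all two-body terms.

\begin{lemma}\label{lem:two}
If $\|Q_r\K\|_1\lesssim r$ for $1\le r\le\xi$ and $\|(1-P_1)\K\|_1\lesssim1$, then $\int\K(\tg_2+2U)=o(\D)$.
\end{lemma}
\begin{proof}
The functions $\tg_2$ and $U$ are bounded, so the high frequencies contribute $O(1)$. The scale $r$ contributes at most $Cr\|Q_r(\tg_2+2U)\|_\infty$. This is $O(r)$ by boundedness, and $O(\D^{1/2}\theta_r^{-1})$ by Lemma~\ref{lem:abs}(a). For $r<\xi$ it is also $O(\D r^{-1/6}+\D\theta_r^{1/3})$ by \eqref{eq:g2}. The sum over $r$ of the minimum of these bounds is $O(\D^{7/8})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
We evaluate the last expectation in \eqref{eq:identity}. Since $L\to\infty$ at fixed $\rho$, explicit integrals may be computed on $\R^3$.

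\emph{Step 1: the two-body term.} The terms that involve only two particles are
\[
\rho\int\big(\Delta u-|\nabla u|^2+\tfrac12v\big)g_2=4\pi\rho+4\pi\rho\int J\tg_2+\rho\int\mathcal R\,g_2 .
\]
This defines $\mathcal R$. Put $u_1=u_0-|x|^{-1}$. By \eqref{eq:scat} and \eqref{eq:J},
\[
\mathcal R=|\nabla u_0|^2-|\nabla u|^2+\Delta\big((\chi(x/\xi)-1)u_1\big).
\]
For $|x|\le\xi$ this equals $2\nabla u_0\cdot\nabla w-|\nabla w|^2$. By \eqref{eq:w} and \eqref{eq:gk}, the region $|x|\le4R$ contributes $O(\rho)$ to $\int\mathcal Rg_2$. For $|x|\ge2R$ we have $|\nabla^j\mathcal R|\lesssim\rho|x|^{-2-j}\jb{x/\xi}^{-4}$. Thus Lemma~\ref{lem:two} applies to $\rho^{-1}(1-\chi(x/2R))\mathcal R$, and we may replace $g_2$ by $1-2U$ there.

For $2R\le|x|\le\xi$, \eqref{eq:w} gives
\[
\mathcal R_B=\frac{4\pi\rho}{|x|^2}+O\Big(\frac1{\xi^3|x|}\Big),\qquad
\mathcal R-\mathcal R_B=\frac{4\pi\rho}{|x|^3}+O\Big(\frac\rho{|x|^4}+\frac1{\xi^3|x|^2}\Big).
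\]
For $|x|\ge\xi$ the difference $\mathcal R-\mathcal R_B$ is $O(|x|^{-5})$, apart from the Laplacian term, whose integral is zero. Also $U=|x|^{-1}+O(|x|^{-2}+\xi^{-1})$ for $|x|\ge2R$. Hence
\begin{equation}\label{eq:step1}
\rho\int\mathcal R\,g_2=\rho\int\mathcal R_B+(16-32)\pi^2\rho^2\log\xi+\rho^2o(\D).
\end{equation}

\emph{Step 2: the three-body part of $-|F|^2$.} This is $-\rho^2\int\nabla u(x_1-x_2)\cdot\nabla u(x_1-x_3)g_3$. The term with two factors $\uc$ is $O(\rho^2)$, by \eqref{eq:gk} and \eqref{eq:core}.

In the term with $\uc(x_1-x_2)$ and $U_s(x_1-x_3)$ we may replace $g_3$ by $\E_{x_1,x_2}X(x_3)$. After symmetrizing in $x_1$ and $x_2$, the kernel is bounded by $C|\nabla\uc(y)|\jb y^5\omega_s(z)$, where $y=x_2-x_1$ and $z=x_3-x_1$. By Lemma~\ref{lem:pair} these terms sum to at most $C\rho^2\sum_sA_*(s)=\rho^2o(\D)$.

The term with two factors $U$ equals
\[
-\rho^2\int(-\Delta U*U)\,\tg_2+\frac{\rho^2}6\int W\tg_3 .
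\]
By \eqref{eq:J}, its first part and the term $4\pi\rho\int J\tg_2$ from Step 1 add up to $\rho^2\int\K\tg_2+O(L^{-3})$, where $\hat\K=k^2(\hat u_B^2-\hat U^2)$. By \eqref{eq:symb}, Lemma~\ref{lem:two} applies to $\K$. The asymptotics of $\hat q$ then gives
\begin{equation}\label{eq:step2}
\int\K\tg_2=\int_{\xi^{-1}\le|k|\le1}\frac{64\pi^4}{|k|^3}\frac{dk}{(2\pi)^3}+o(\D)=32\pi^2\log\xi+o(\D).
\end{equation}

We split $W=W^{\rm hi}+P_\ell^{\otimes3}W$. The low part contributes $-\E\wick{m|\A m|^2}(0)$. Removing the Wick ordering produces terms with coinciding particles. Let $h_1,h_2,h_3$ be the kernels of the three factors. Since $\E X=0$, these terms are multiples of $\rho^{-1}\E X(h_ih_j)X(h_k)$ and of $\rho^{-2}\int h_1h_2h_3$. They are at most $C_\kappa\rho^2\D^{1/2}$. Hence the low part is $-\langle m,|\A m|^2\rangle+\rho^2o(\D)$.

\emph{Step 3: the terms linear in $G$.} By \eqref{eq:wick},
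\begin{align}
\E_0[\dv G-2F\cdot G]={}&\frac{\rho^2}6\int\Delta T\,\tg_3-\rho^3\int\nabla u(x_1-x_4)\cdot\nabla_1T\;\E_{x_1,x_4}\wick{X(x_2)X(x_3)}\nonumber\\
&-2\rho^2\int\nabla u(x_1-x_2)\cdot\nabla_1T\;\E_{x_1,x_2}X(x_3).\label{eq:FG}
\end{align}
Consider the second term. In the part with $\uc$ and $T_r$ we symmetrize in $x_1$ and $x_4$. Lemma~\ref{lem:abs}(a) then bounds it by $C\rho^3r^2\lambda_r\bar\sigma_r^2\D\lesssim\rho^{7/3}\lambda_r\D$. In the part with $U$ we use \eqref{eq:center}. The term with $\tg_3(x_4,x_2,x_3)$ combines with the first term in \eqref{eq:FG} to give the symbol $-\frac{\rho^2}6\sum_i\varepsilon(k_i)\hat T$. By the definition of $T$, this cancels the term $\frac{\rho^2}6\int W^{\rm hi}\tg_3$ from Step 2.

The only other non-zero term contains $\tg_4$. For given $U_s$ and $T_r$, it is bounded by $C\rho^2\lambda_r$ times
\[
\begin{cases}
\rho r^2s^2A_4(s,s,r,r),& s\le r,\\
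\rho r^3sA_4(r,r,r,s),& r<s<\xi,\\
\rho r^4A_4(r,r,r,\xi),& s=\xi .
\end{cases}
\]
In the first case we symmetrized in $x_1$ and $x_4$. In the last case we symmetrized in $x_1,x_2,x_3$, and used $\sum_i\nabla_iT_{r,t}=0$, \eqref{eq:Tnorms} and $\|\nabla^2U_\xi\|_1\lesssim1$.

Let $r_-=r\wedge s$ and $r_+=r\vee s$. By Lemma~\ref{lem:first}, each of the three expressions is at most $C\D(r_-/r_+)^{1/2}$. By \eqref{eq:g4} at the scale $r_-$, each is also at most $C\D(r_+/r_-)^4\theta_{r_-}^{1/8}$. A geometric mean of the two bounds is $C\D(r_-/r_+)^{1/4}\theta_{r_-}^{1/144}$. Since $r_-\lesssim\ell$, the total is $\rho^2o(\D)$.

Now consider the last term in \eqref{eq:FG}, with a piece $T_{r,t}$. Let $t_3\in\{r,t\}$ be the scale of $x_3$, and let $t'$ be the other of the two scales. By Lemmas~\ref{lem:T} and~\ref{lem:pair}, the part with $\uc$ is at most $C\rho^2(r/t')^3A_*(t_3)\lesssim\rho^2A_*(t)$. These terms sum to $\rho^2o(\D)$.

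The kernel $\nabla U_s(x_1-x_2)\cdot\nabla_1T_{r,t}$ has scales $(r\wedge s,r\wedge s,t_3)$ and norm
\begin{equation}\label{eq:norm3}
O\big(r^3s(s\vee t')^{-3}\big).
\end{equation}
It is integrated against $\tg_3+\tg_2(x_1-x_3)+\tg_2(x_2-x_3)$. By \eqref{eq:g3} and the boundedness of $\tg_3$, the integral against $\tg_3$ is at most $C\min(\tau,\D\tau^{-1/6})$, where $\tau=s\vee t$. There are $O((1+\log_+\tau)^2)$ terms for each $\tau$, so their sum is $o(\D)$.

The sum of the norms \eqref{eq:norm3} at fixed $t_3$ is $O(t_3)$. Therefore Lemma~\ref{lem:two} allows us to replace $\tg_2$ by $-2U$. With $\Sigma=\sum_{\rm cyc}U_{12}U_{13}$, the last term in \eqref{eq:FG} becomes
\begin{equation}\label{eq:step3}
4\rho^2\int\nabla U_{12}\cdot\nabla_1T\,(U_{13}+U_{23})+\rho^2o(\D)=\frac{2\rho^2}3\int\nabla T\cdot\nabla\Sigma+\rho^2o(\D).
\end{equation}

\emph{Step 4: the term $-|G|^2$.} Put $\Gamma(y,z)=\nabla_1T(0,y,z)$. By \eqref{eq:prod},
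\[
\E_0|G|^2=\frac{\rho^4}4\int\Gamma(y,z)\cdot\Gamma(y',z')\,\E_0\wick{X^{\otimes4}}
+\rho^3\int\Gamma(y,z)\cdot\Gamma(y,z')\,\E_{0,y}\wick{X(z)X(z')}+\frac{\rho^2}2\int|\Gamma|^2g_3 .
\]
In the first two terms we insert $T_r$ and $T_{r'}$ with $r\le r'$. We express the expectations by the $\tg_n$ and use \eqref{eq:Tnorms} and Lemma~\ref{lem:first}. The two terms are then bounded, respectively, by
\[
C\D\rho^4\lambda_r^2r^3r'^3\,r^{-1}\hat\sigma_r\sigma_{r'}^2\lesssim\D\rho^2\lambda_r^2\theta_r^{1/2},\qquad
C\D\rho^3\lambda_r^2r^3\min(1,r^{-1}\hat\sigma_r^2)\lesssim\D\rho^2\lambda_r^2\theta_r^{1/4}.
\]
Their sum over $r\le r'\lesssim\ell$ is $\rho^2o(\D)$.

In the last term we insert pieces $T_{r,t}$ and $T_{r',t'}$ with $r\le r'$. By \eqref{eq:Tnorms} the product of their gradients has norm at most $C\min(r^3/t'^3,r'^3/t^3)\lesssim(r/(t\vee t'))^{3/2}$, and it has scale $r$. At that scale $g_3-1$ is bounded by $C\min(1,\D/r)$, by Lemma~\ref{lem:first} and \eqref{eq:g3}. Hence
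\begin{equation}\label{eq:step4}
\E_0|G|^2=\frac{\rho^2}6\int|\nabla T|^2+\rho^2o(\D).
\end{equation}

\emph{Step 5: the coefficient.} With $K=k_1^2+k_2^2+k_3^2$, the main terms of \eqref{eq:step3} and \eqref{eq:step4} contribute
\[
\rho^2\int K\Big(\frac23\hat T\hat\Sigma-\frac16\hat T^2\Big)\frac{dk_1dk_2}{(2\pi)^6}.
\]
By the proof of Lemma~\ref{lem:T}, the frequency region of a piece $(r,t)$ contributes $O(r/t)$ to the integral. The same is true if $\hat U$ is replaced by $4\pi/k^2$ and $\varepsilon(k)$ by $k^2$. For $C\le r\le\ell/C$ and $t<\xi$, this replacement changes the contribution by $O((r/t)(r^{-1}+\theta_t))$, and these errors have a bounded sum. All other pieces contribute at most $C_\kappa$ in total. By Appendix~\ref{app}, the integral is therefore $(64\sqrt3\,\pi-\frac{304}3\pi^2)\log\xi+O(C_\kappa)$.

Adding the logarithms from \eqref{eq:step1} and \eqref{eq:step2}, we get
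\[
\Big(16\pi^2-\frac{304}3\pi^2+64\sqrt3\,\pi\Big)\rho^2\log\xi=32\pi\Big(\frac{4\pi}3-\sqrt3\Big)\rho^2\log\rho+O(\rho^2).
\]
Together with \eqref{eq:LHY} this proves the proposition.
\end{proof}

\section{The energy at long distances}\label{sec:long}

It remains to absorb the cubic term in Proposition~\ref{prop:short} into the square. We put
\[
\beta=\nn{m_1}_2,\qquad\gamma=\nn{m_0}_4^2,\qquad\text{so that}\qquad\beta+\gamma\lesssim\xi^{-1}\D^{1/2}.
\]
All stationary fields $Z$ in this section have moments bounded by powers of $\xi$. By the tail bound in Lemma~\ref{lem:dens},
\begin{equation}\label{eq:bounded}
\nn{n_\ell Z}_2\lesssim\nn Z_2+\rho^{10}.
\end{equation}
We omit such terms $\rho^{10}$ below. Since $|m|\lesssim n_\ell$, it follows that $\nn m_4^2\lesssim\beta+\gamma$. It also follows that $\E_0|Y|^2\lesssim\nn Y_2^2$ if $Y$ has scale $\ell$.

Let $Y=P_\ell Y'$ be a stationary vector field that is a Lipschitz function of $m$. When $Y(x_j)$ is differentiated with respect to $x_j$, there is a term from the dependence of $m$ on $x_j$. Accordingly, let $\iota(x)$ be the sum over $\alpha$ of the derivatives of $Y_\alpha(x)$ when $m$ is varied in the direction $-\rho^{-1}\partial_\alpha p_\ell(\cdot-x)$. This field has scale $\ell$. We put
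\[
I(Y)=\E_0\,\iota=\langle1+P_{\ell/4}X,\iota\rangle,\qquad \|Y\|_*=\nn Y_2+\xi\nn{\nabla Y}_2,\qquad\mathcal L=\nabla+2\A .
\]

\begin{lemma}\label{lem:stein}
We have
\[
\big|2\E_0[\Theta\cdot Y]-\langle\mathcal Lm,Y'\rangle-2\langle m\A m,Y\rangle+I(Y)\big|\le\rho\,o(\D)^{1/2}\|Y\|_* .
\]
\end{lemma}
\begin{proof}
An integration by parts gives $2\E_0[\nabla\log\Psi\cdot Y]=\langle\nabla m,Y'\rangle-I(Y)$. By Lemma~\ref{lem:G}(c), the term with $G$ is at most $C\rho\ell\lambda_\ell\D^{1/2}\nn{\nabla Y}_2$, which is of the required size.

In the core part of $F$ we symmetrize in the pair. We use $|Y(x)-Y(y)|\lesssim\jb{x-y}^5(\omega_\ell*|\nabla Y|)(x)$ and the calculation that gave \eqref{eq:Z}. This part is then at most $C(\rho+\ell^{-3/2})\nn{\nabla Y}_2$.

The part of $\E_0[F\cdot Y]$ that contains $U$ is $\langle\A m,Y'\rangle+\langle\wick{X\A X},Y\rangle$. For a product of two factors of scale at least $\ell/C$, the Wick ordering changes the field by at most $C_\kappa\rho$ in $\nn\cdot_2$. It remains to estimate $\langle\wick{X\A X}-\wick{m\A m},Y\rangle$. The bilinear expression in it has the symbol
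\[
\tfrac i2\rho\big(\mathcal V(k_1)+\mathcal V(k_2)\big)\big(1-\chi(\ell k_1)\chi(\ell k_2)\big),\qquad\mathcal V(k)=k\hat U(k),
\]
and only $|k_1+k_2|\le2/\ell$ matters. Decompose the two factors into scales $s\le s'$. Then $s\lesssim\ell$.

Suppose first that $s'<8s$. Since $\mathcal V$ is odd, the symbol is $k_1+k_2$ times a smooth symbol of size $\theta_s$. The term therefore pairs $\nabla Y$ with $\theta_sP_{\ell/2}Z$, where $Z$ is as in Lemma~\ref{lem:abs}(c) with $n=2$. By that lemma and \eqref{eq:g4},
\[
\theta_s\nn{P_{\ell/2}Z}_2\lesssim\xi^{-1}\big(\theta_s^{1/16}\D^{1/2}+C_\kappa\theta_s^{1/4}\D^{1/4}\big).
\]
The sum over $s\lesssim\ell$ is $\xi^{-1}o(\D)^{1/2}$.

Suppose next that $s'\ge8s$. Then $|k_1+k_2|\approx1/s$, so only $s\approx\ell$ contributes. Apart from the Wick correction, H\"older's inequality bounds the term by
\[
C\rho ss'\,\nn{P_{s/2}X}_4\,\nn{P_{s'/2}X}_4\,\nn{\nabla Y}_2 .
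\]
For $s\gtrsim\ell$, \eqref{eq:L4} gives
\[
(s/\xi)\nn{P_sX}_4\lesssim\xi^{-1/2}\big((s/\xi)^{1/16}\D^{1/4}+C_\kappa\D^{1/8}\big).
\]
The sum of these terms is thus at most $C\xi^{-1}(\kappa^{1/16}\D^{1/2}+C_\kappa\D^{3/8})\nn{\nabla Y}_2$.
\end{proof}

\begin{lemma}\label{lem:gamma}
If $\kappa$ and then $\rho$ are small enough, then $\gamma^2\le C\eta^2\rho\D+C_\kappa\rho$.
\end{lemma}
\begin{proof}
Let $Y'$ be the result of applying the multiplier $ik/\varepsilon(k)$ to $m_0^3$. Since $m$ has no zero mode, $\langle\mathcal Lm,Y'\rangle=\langle m,m_0^3\rangle\ge\gamma^2$. The multiplier is bounded by $C\xi/\jb{\xi k}$, so $\|Y\|_*\lesssim\xi\eta\gamma$. The kernel that maps $m_0^3$ to $Y$ is bounded by $C_\kappa\xi^{-2}$, and hence $|I(Y)|\le C_\kappa\xi^{-1}\gamma$. Moreover $\nn{m\A m}_2\lesssim\rho\D^{1/2}$ and $\E_0|\Theta|^2\le\rho^2\D$. Lemma~\ref{lem:stein} now gives $\gamma^2\le\xi^{-1}\gamma\,(C\eta\D^{1/2}+C_\kappa)$.
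\end{proof}

\begin{proposition}\label{prop:long}
There is $c>0$, depending only on $R$, such that
\[
\E_0|\Theta|^2-\langle m,|\A m|^2\rangle\ge c\rho^2\D-C\rho\gamma^2-\rho^2o(\D).
\]
\end{proposition}
\begin{proof}
Let $\mathcal T$ be the multiplier $\rho\hat U/(1+2\rho\hat U)$. Then $\mathcal T\mathcal L=\A$, and the symbol of $\mathcal T$ is $O(\jb{\xi k}^{-2})$. We take
\[
Y=Y_1+Y_2,\qquad Y_1=P_\ell\A m_1,\qquad Y_2=P_\ell\mathcal T(m_0\A m_0).
\]
These fields satisfy $\|Y_1\|_*\lesssim\beta/\xi$ and $\|Y_2\|_*\lesssim\gamma/\xi$.

We first show that $I(Y)=\rho^2o(\D)$. Let $\one_\eta$ be the indicator of $|m|>\eta$, so that $\nn{\one_\eta}_2\le\eta^{-2}\gamma$. A variation $\delta m$ changes $m_1$ by $\one_\eta\delta m$ and $m_0$ by $(1-\one_\eta)\delta m$. The kernel of $P_\ell\A$ is bounded by $C_\kappa\xi^{-4}$. The kernel of $P_\ell\mathcal T$ is bounded by $C_\kappa\xi^{-3}$ and has $L^1$ norm at most $C_\kappa$. It follows that the terms of $\iota$ that contain $\one_\eta$ have norm at most
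\[
C_\kappa\xi^{-3}\big(\nn{\one_\eta}_2+\nn{\one_\eta}_4\nn{m_0}_4\big)\le C_\kappa\rho^2\D^{1/2}.
\]
The remaining terms are a Fourier multiplier of norm at most $C_\kappa\xi^{-3}$ applied to $m_0$. Since $|\E m_0|=|\E m_1|\le\beta$, they contribute at most $C_\kappa\xi^{-3}(\beta+\nn{P_{\ell/4}X}_2\nn{m_0}_2)\le C_\kappa\rho^2\D^{1/2}$ to $I(Y)$.

Next, $\E_0|Y|^2=\langle1+P_{\ell/4}X,|Y|^2\rangle$. The field $P_{\ell/4}X-m$ is $\ell$ times the divergence of a field bounded by $Cn_\ell$. By \eqref{eq:bounded} we may thus replace $P_{\ell/4}X$ by $m$, with an error $O(\kappa\rho^2\D)$.

We write $\E_0|\Theta|^2=\E_0|\Theta-Y|^2+2\E_0[\Theta\cdot Y]-\E_0|Y|^2$ and apply Lemma~\ref{lem:stein}. This yields
\begin{align}
\E_0|\Theta|^2-\langle m,|\A m|^2\rangle={}&\E_0|\Theta-Y|^2+\Big[\langle\mathcal Lm,\A m_1\rangle-\nn Y_2^2\Big]\nonumber\\
&+\Big[\langle\A m,m_0\A m_0\rangle-\langle m,|\A m-Y|^2\rangle\Big]+\rho^2o(\D).\label{eq:brackets}
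\end{align}

In the second bracket, $\A m-Y=\A m_0+Z$, where $Z=(1-P_\ell)\A m_1-Y_2$ satisfies $\nn Z_2\lesssim(\kappa\beta+\gamma)/\xi$. The terms that are cubic in $m_0$ cancel, and the bracket equals
\[
\langle\A m_1,m_0\A m_0\rangle-\langle m_1,|\A m_0|^2\rangle-2\langle m\A m_0,Z\rangle-\langle m,|Z|^2\rangle .
\]
By H\"older's inequality and \eqref{eq:bounded}, this is $O\big(\rho(\kappa\beta^2+\beta\gamma+\gamma^2)\big)$.

In the first bracket, $\nn Y_2^2=\nn{Y_1}_2^2+O(\rho(\beta\gamma+\gamma^2))$. Only frequencies $|k|\le2/\ell$ occur. By \eqref{eq:symb}, replacing $\hat U$ by $\hat u_B$ changes the two quadratic forms by at most $C_\kappa\rho\xi^{-1}(\nn m_2+\beta)\beta=\rho^2o(\D)$. After this replacement, \eqref{eq:J} gives
\begin{align*}
\langle\mathcal Lm,\A m_1\rangle-\nn{Y_1}_2^2&\ge4\pi\rho\big(\langle m+J*m,m_1\rangle-\langle J*m_1,m_1\rangle\big)\\
&=4\pi\rho\big(\beta^2+\langle m_0+J*m_0,m_1\rangle\big).
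\end{align*}
Wherever $m_1\ne0$ we have $m_0=\eta\operatorname{sign}m_1$. Since $J$ is a probability density, $|J*m_0|\le\eta$ everywhere. The last inner product is therefore non-negative. For small $\kappa$, the right side of \eqref{eq:brackets} is thus at least
\begin{equation}\label{eq:margin}
\E_0|\Theta-Y|^2+\rho\beta^2-C\rho\gamma^2-\rho^2o(\D).
\end{equation}

It remains to bound $\D$ by these quantities. We have
\[
\E_0|\Theta|^2\le2\E_0|\Theta-Y|^2+C\rho(\beta^2+\gamma^2),\qquad \nn m_4^4\lesssim\beta^2+\gamma^2 .
\]
In the maximum that occurs in $\D$, the scales $r\le\ell$ give $o(\D)$ by \eqref{eq:L4}. For $r\ge2\ell$ we have $P_rX=P_rm$, so these scales give at most $C\rho^{-1}\nn m_4^4$. Hence
\[
\rho^2\D\lesssim\E_0|\Theta-Y|^2+\rho\beta^2+\rho\gamma^2+\rho^2o(\D).
\]
Together with \eqref{eq:margin} this proves the proposition.
\end{proof}

\section{Proof of the lower bound}

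\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Propositions~\ref{prop:short} and~\ref{prop:long} and Lemma~\ref{lem:gamma} give
\[
E_N/N\ge e_{\rm W}(\rho)+\rho^2\big(c\D-C\eta^2\D-o(\D)\big),
\]
where $c$ and $C$ do not depend on $\eta$ or $\kappa$. Choose $\eta$ so that $C\eta^2\le c/2$. Then choose $\kappa$, and require $\rho$ to be small, so that $|o(\D)|\le\frac c2\D+C_\kappa$. Since $\D$ is finite, $E_N/N\ge e_{\rm W}(\rho)-C_\kappa\rho^2$. The parameters $\eta$ and $\kappa$ depend only on $R$, which completes the proof.
\end{proof}

\appendix

\section{The three-body integral}\label{app}

Let $\hat W_0$ and $\hat\Sigma_0$ be the symbols of $W$ and $\Sigma$ with $\hat U$ replaced by $4\pi/k^2$. We show that
\[
\mathcal I:=\int_{\xi^{-2}\le K\le1}\Big(\frac23\hat W_0\hat\Sigma_0-\frac{\hat W_0^2}{6K}\Big)\frac{dk_1dk_2}{(2\pi)^6}=\Big(64\sqrt3\,\pi-\frac{304}3\pi^2\Big)\log\xi .
\]
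Put $x_j=k_j^2$, so that $K=x_1+x_2+x_3$, and let $H=K^2-2\sum_jx_j^2$. Then $dk_1dk_2=\pi^2dx_1dx_2dx_3$ on the cone $H\ge0$. Since $2k_2\cdot k_3=x_1-x_2-x_3$,
\[
\hat W_0=-\frac{16\pi^2H}{x_1x_2x_3},\qquad\hat\Sigma_0=\frac{16\pi^2K}{x_1x_2x_3}.
\]
The integrand is homogeneous of degree $-3$ in $x$. Hence
\[
\mathcal I=-\frac43\,\mathcal I_0\log\xi,\qquad\mathcal I_0=\int_{K=1,\ H\ge0}\frac{4H+H^2}{(x_1x_2x_3)^2}\,dx_1dx_2 .
\]
Substitute $x_j=\frac13\big(1+\sqrt s\cos(\varphi+2\pi j/3)\big)$ with $0\le s\le1$. Then
\[
H=\frac{1-s}3,\qquad27x_1x_2x_3=1-\frac{3s}4+\frac{s^{3/2}}4\cos3\varphi,\qquad dx_1dx_2=\frac{ds\,d\varphi}{12\sqrt3}.
\]
We use $\int_0^{2\pi}(A+B\cos3\varphi)^{-2}d\varphi=2\pi A(A^2-B^2)^{-3/2}$, where in our case $A^2-B^2=(1-s)(1-s/4)^2$. With $1-s=t^2$ we find
\[
\mathcal I_0=\frac{432\pi}{\sqrt3}\int_0^1\frac{(1+3t^2)(12+t^2)}{(3+t^2)^3}\,dt=\frac{432\pi}{\sqrt3}\Big(\frac{19\pi}{36\sqrt3}-\frac13\Big)=76\pi^2-48\sqrt3\,\pi .
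\]
This proves the formula.

\end{document}
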